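# Smooth models on the disc for systems of subpolynomial entropy growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the classical problem of finding smooth models for abstract measure preserving systems. The main result is that every ergodic transformation of subpolynomial entropy growth is isomorphic to a $C^\infty$ area preserving pseudo-rotation of the disc. The same holds on the sphere, the annulus and the torus. The class includes the horocycle maps, Chacon's transformation, the interval exchanges, and all ergodic diffeomorphisms of any dimension whose derivatives grow polynomially.

## 1 Introduction

In 1932 von Neumann [vN] suggested that abstract measure preserving systems should have differentiable models. By a *smooth model* we mean an isomorphic $C^\infty$ diffeomorphism of a compact manifold preserving a smooth positive volume. Such a model has finite entropy, and for a long time no other restriction was known. A recent preprint [O1] gives an ergodic transformation of entropy zero with no smooth model in any dimension. The positive side of the problem remains:

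> Which ergodic transformations have smooth models, and in how low a dimension?

On the circle the only ergodic examples are rotations. On a surface, an ergodic example of positive entropy is a Bernoulli shift times a finite rotation [Pe]. The first undecided case is therefore entropy zero in dimension two.

The main tool here is the method of conjugacy of Anosov and Katok [AK]. It realizes weakly mixing systems [AK, FS], all Liouville rotations [FSW], and certain rotations whose angle differs from the boundary rotation number [Bh]. Foreman and Weiss [FW] identified the systems produced by its untwisted form as the strongly uniform circular systems. They proposed that the method should reach all systems of entropy zero with a Liouville rotation factor. In its usual form the method produces rigid systems, and realizing even an odometer or a Diophantine rotation was posed as a problem [FK, FW, Bu].

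Recently Wang, Yu and Zhou [WYZ] constructed mixing pseudo-rotations of the disc, and [O2] gives simple Lebesgue spectrum on the three-torus. These works build examples having a given property. We realize a system that is given in advance.

For a finite partition $\mathcal P$ write $H_N(\mathcal P)=H(\bigvee_{i<N}T^{-i}\mathcal P)$. Say that $T$ has *subpolynomial entropy growth* if there are finite partitions $\mathcal P_1\le\mathcal P_2\le\cdots$ whose translates together generate, such that
$$H_N(\mathcal P_k)=O(N^\gamma)\qquad\text{for every }k\text{ and every }\gamma>0 .$$

**Theorem 1 (Main result).** *Let $M$ be the disc, the sphere, the annulus or the two-torus, with its standard area and circle action. Let $T$ be an invertible ergodic transformation of a standard non-atomic probability space $(X,\mu)$, with subpolynomial entropy growth. Then $T$ is isomorphic to a $C^\infty$ area preserving diffeomorphism $f$ of $M$.*

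*Moreover $f$ is a $C^\infty$ limit of conjugates of rational rotations, and its only periodic points are the fixed points of the circle action.*

By [O1] the hypothesis cannot be weakened to entropy zero. We do not claim that it is necessary.

**Applications of Theorem 1.** The hypothesis is easy to check.

**Corollary 2.** *The following non-atomic ergodic systems have models as in Theorem 1:*

1. *systems with discrete spectrum, in particular odometers and irrational rotations;*
2. *interval exchanges, and subshifts with at most $\exp(N^{o(1)})$ words of length $N$;*
3. *diffeomorphisms $g$ of compact manifolds with $\|Dg^N\|\le\exp(N^{o(1)})$, with any invariant measure.*

Thus the time-one map of the horocycle flow on a compact quotient is isomorphic to a pseudo-rotation of the disc, which is then mixing of all orders [Ma]. Chacon's transformation gives a pseudo-rotation with no nontrivial factors that commutes measurably only with its powers [dJ].

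**The plan of the proof.** Each periodic approximation carries a short stretch of time during which a rectangle is violently deformed and then restored. A tiny perturbation inserted in the middle of this stretch has a large effect. Section 3 shows that such perturbations can perform any permutation of a very fine grid, up to a small measure. It also shows that they can build the corresponding stretch for the next approximation *exactly*, which keeps all the approximations periodic.

Section 4 codes $T$ by rectangles. Section 5 carries out the method of conjugacy. The conjugacies are enormous, but we perturb only where they are polynomially bounded, so the periods need to grow only slightly faster than polynomially. Section 6 passes to the limit.

The closest earlier construction is [WYZ]. It also copies shears from one scale to the next, and changes the conjugacy by one factor from column to column so that common factors cancel. Conjugating tiny maps by long words is familiar from distortion in diffeomorphism groups [CF, Av]. The view of the baker's map as a tape on which one computes goes back to Moore [Mo].

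## 2 Preliminaries

### 2.1 Conventions

Let $\mathbb A=(\mathbb R/\mathbb Z)\times[0,1]$, with area $\lambda$ and rotations $R_\alpha(x,y)=(x+\alpha,y)$. Let $Q=[0,1]^2$. The diffeomorphisms we construct are $C^\infty$ and preserve area. Products are compositions, $[a,b]=aba^{-1}b^{-1}$, and logarithms have base 2.

A Hamiltonian $G$ generates $\dot x=\partial_yG$, $\dot y=-\partial_xG$. A *horizontal shear* is the time-one map of a Hamiltonian $\Phi(y)$, and a *vertical shear* is that of a Hamiltonian $\Psi(x)$. We often use the fact that $aba^{-1}$ depends only on $b$ and on the restriction of $a$ to the support of $b$.

### 2.2 The parameters

Fix $T$ and the partitions $\mathcal P_k$. If one of them defines an aperiodic process, discard its predecessors. Then either the $\mathcal P_1$-process is aperiodic or all the processes are periodic.

Take a large integer $A$ and then a large integer $q_0$. The constants $C,c,c_r$ may change from line to line, but do not depend on $n$, $T$, $A$ or $q_0$. Put $p_0=1$ and $A_0=A+1$. For $n\ge1$ let $k_n$ be the largest $k\le n$ such that
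$$H_N(\mathcal P_k)\le N^{1/(2(A+k)^2)}\quad\text{for all }N\ge q_{n-1},$$
and put $A_n=A+k_n$. Then $k_n$ and $A_n$ are nondecreasing and tend to infinity.

Let $q_{n+1}$ be the integer in $[q_n^{A_n},q_n^{A_n}+q_n)$ with $p_nq_{n+1}\equiv-1\pmod{q_n}$. Put $p_{n+1}=(1+p_nq_{n+1})/q_n$ and $\alpha_n=p_n/q_n$. These fractions are reduced, and
$$\alpha_{n+1}=\alpha_n+\frac1{q_nq_{n+1}},\qquad q_n\alpha_{n+1}\equiv\frac1{q_{n+1}}\pmod 1.\tag{1}$$
Since $10q_{n+1}\le q_{n-1}^{2A_n^2}$, we have
$$H_{10q_{n+1}}(\mathcal P_{k_n})\le q_{n-1}.\tag{2}$$
Also $n+A\le\log\log q_{n-1}$ and $\log q_{n+1}\le(\log q_{n-1})^2$. For $n\ge1$ set
$$\eta_n=(n+10)^{-2},\qquad L_n=q_{n-1}^2,\qquad \ell_n=L_n^6,\qquad s_n=(\log q_{n+1})^2 .$$
Fixed powers of $1/\eta_n$ and of $\log q_{n+1}$ are negligible compared with fixed positive powers of $q_{n-1}$. We use this without comment.

Put $Q_n=[\eta_n,1-\eta_n]^2$ and $Q_n^+=[\eta_n/2,1-\eta_n/2]^2$. The maps
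$$c_{n,t}(u,y)=(t\alpha_n+u/q_n,\;y),\qquad t\in\mathbb Z/q_n,$$
send $Q$ onto the $q_n$ *columns* of level $n$. Writing $R_n=R_{\alpha_n}$, we have $R_nc_{n,t}=c_{n,t+1}$.

### 2.3 Bounded and small maps

A function or map is *$q$-bounded* if for every $r$ its derivatives up to order $r$ are at most $q^{c_r}$. Compositions of a fixed number of $q$-bounded maps are $q$-bounded. So are inverses, since the Jacobians equal 1.

A Hamiltonian $G$, possibly time dependent, is *$n$-small* if $q_{n+1}G$ is $q_n$-bounded. Its time-one map is also called $n$-small. For large $A$ such a map moves points by at most $q_n^c/q_{n+1}$, has Lipschitz constant at most 2, and is $q_n$-bounded, by Gronwall's inequality.

When $n$ is fixed we drop it from the notation and use primes for level $n+1$. Thus $q=q_n$, $q'=q_{n+1}$, $c_t=c_{n,t}$ and $c'_t=c_{n+1,t}$.

## 3 Programs of shears

Everything in this section takes place in the square $Q$.

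### 3.1 Letters and programs

**Definition 3.** An *$n$-letter* is a map $[\mathsf V,\mathsf H]^{\pm1}$, where $\mathsf V$ and $\mathsf H$ are a vertical and a horizontal shear satisfying the following conditions.

- Their Hamiltonians are $q_{n-1}$-bounded and are supported in intervals $I$ and $J$ respectively.
- If $d$ bounds their displacements, the product of the $d$-neighborhoods of $I$ and $J$ lies in $Q_n$.

A letter is the identity outside this product. A *word* is a product of letters, and $|W|$ is the number of its letters. A *program* is a list of words $W_1,\dots,W_r$, and its *length* is $\sum(2|W_i|+1)$. The program *computes* a map $\Xi$ if
$$\Xi=(W_r^{-1}g_rW_r)\cdots(W_1^{-1}g_1W_1),$$
where the $g_i$ are time-one maps of $n$-small Hamiltonians supported in $Q_n$.

The next lemma turns plane shears into letters, after a change of scale.

**Lemma 4.** *Let $S$ be a horizontal or vertical shear of $\mathbb R^2$ whose displacement on $[-2\rho,2\rho]^2$ is at most $10\rho$. Then $S$ agrees on $[-\rho,\rho]^2$ with a map $[\mathsf V,\mathsf H]^{\pm1}$, where $\mathsf V,\mathsf H$ have Hamiltonians supported in $[-2\rho,2\rho]$ and displacements at most $C\rho$.*

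$\vdash$ Suppose $S$ is horizontal, with Hamiltonian $\Phi$ and $\Phi(0)=0$. Fix a cutoff $\chi$ equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Let $\mathsf H$ and $\mathsf V$ have Hamiltonians $\chi(y/\rho)\Phi(y)$ and $-4\rho x\chi(x/\rho)$. For $z\in[-\rho,\rho]^2$, the point $\mathsf V^{-1}z$ lies $4\rho$ below $z$, so it is fixed by $\mathsf H$. Hence $[\mathsf H,\mathsf V]z=\mathsf Hz=Sz$. The vertical case is symmetric. $\dashv$

### 3.2 Computing permutations

Let $\beta$ be the largest power of $1/2$ below $\eta/C_0$, for a large constant $C_0$. The *tiles* are the dyadic squares of side $\beta$ inside $[2\eta,1-2\eta]^2$. They cover all but $C\eta$ of the area of $Q$. The *fine squares* are the dyadic squares of side $2^{-L}$. A permutation of the fine squares inside the tiles is extended by the identity to the other fine squares.

**Proposition 5.** *There is a program of length at most $\ell/2$, using at most $C\eta^{-2}$ different letters, with the following property. For every permutation $\pi$ of the fine squares inside the tiles, it computes a map $\tilde\pi$ such that, outside a set of area $\eta$, $\tilde\pi$ maps each fine square $\Delta$ into $\pi(\Delta)$.*

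$\vdash$ **Reduction to one digit.** Number the tiles $1,\dots,k$ so that consecutive tiles are adjacent. Run through the pairs $(k-1,k),\dots,(1,2)$. In each pair, move all fine squares destined for tile 1 into the earlier tile, and at the last step put them in their final places. Repeat for tile 2, and so on.

This writes $\pi$ as a product of at most $k^2\le C\eta^{-4}$ permutations, each supported in a *block* of $2\times2$ tiles. The list of blocks does not depend on $\pi$.

Rescale a block to $[0,1]^2$. Write the binary digits of a point $(x,y)$ on a tape,
$$\dots y_2\,y_1\,.\,x_1\,x_2\dots$$
A fine square is specified by a central window of $d\le2L$ digits. Beneš's theorem [Be] says that every permutation of $\{0,1\}^d$ is a product of $2d-1$ permutations changing only the coordinates $1,2,\dots,d,\dots,2,1$ respectively. Each factor adds to one *target* digit, modulo 2, a function of the other $d-1$ digits. It suffices to treat such a factor.

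**Moving along the tape.** Let $B$ be the baker's map, which shifts the tape, and let $E$ exchange $x_1$ and $y_1$. On $[0,1]^2$ both are products of boundedly many linear shears and shears with step displacement:

- For $B$, apply $\operatorname{diag}(2,1/2)$, a product of four linear shears. Then raise the part $x>1$ by $1/2$, and move the part $y>1/2$ left by 1.
- The map $E$ permutes the four quadrants. One shear puts them in four different columns, and a second puts them in four different rows. A third permutes the columns, and two more reassemble the square.

Smooth the steps within distance $\delta=L^{-7}$ of their jumps, and apply Lemma 4 with a constant $\rho$. If $C_0$ is large this gives $n$-letters, boundedly many for each block. A product of $m$ maps $B^{\pm1},E$ is thereby replaced by a word that agrees with it on the block outside a set of area $Cm\delta$.

**Changing the digit.** Let $N=L^2$. Shift the window to the positions $y_1,\dots,y_d$. Then carry the target digit to the position $x_N$ by adjacent transpositions, each of the form $B^{-j}EB^j$. The resulting map $W_0$ is a product of at most $CN^2$ factors, and it leaves the other window digits among $y_1,\dots,y_d$. Let $W$ be the corresponding word.

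Let $F(y)\in\{0,1\}$ be the required function of those other digits. The map $x\mapsto x+2^{-N}F(y)$ adds $F(y)$ to the target digit. Its carry affects only $x_1,\dots,x_{N-1}$, which are not window digits.

Smooth $F$ within $\delta2^{-d}$ of its jumps. Cut off the Hamiltonian $2^{-N}\int_0^yF$ within $\delta$ of the boundary of the block, so that it is supported in the block. Let $g$ be its time-one map. In the original scale this Hamiltonian has $C^r$ norm at most
$$2^{-L^2+2rL}q^{c_r}\le2^{-L^2/2+2r^2}q^{c_r}.$$
Since $2^{L^2/2}\ge q'$, it is $n$-small.

The map $W^{-1}gW$ sends a point $z$ of the block to the correct fine square, provided that $W=W_0$ at both $z$ and $W_0^{-1}gW_0z$, and that $W_0z$ avoids the smoothing regions of $g$. These conditions fail on area at most $C|W|\delta$. A point outside the block is moved only if $W$ sends it into the block. Since $W$ preserves area, such points also have area at most $C|W|\delta$.

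The words $W$ do not depend on $\pi$, and the total length is at most $C\eta^{-4}L^5\le\ell/2$. The errors add, to at most $C\ell\delta\le\eta$. $\dashv$

### 3.3 Computing the letters of the next level

We need a saddle to which escaping orbits never return. Let $\theta=(3+\sqrt5)/2$, $D=\operatorname{diag}(\theta,\theta^{-1})$ and $\Omega=[-2,2]^2$.

**Lemma 6.** *For each $m\ge1$ there is a product $W$ of $2m+6$ plane shears, taken from a fixed finite list, such that:*

1. *all partial products map $\Omega$ into $[-Cm,Cm]^2$;*
2. *if $z\in\Omega$ and either $Wz$ or $D^mz$ lies in $\Omega$, then $Wz=D^mz$.*

$\vdash$ Let $a(t)$ be smooth, odd, bounded and nondecreasing, with $a(t)=t$ for $|t|\le3$. Let $F$ be the shear $x\mapsto x+a(y)$ followed by the shear $y\mapsto y+a(x)$. Its linear part at the origin is $ODO^{-1}$, where $O$ is a rotation through an acute angle. This rotation is a product of three linear shears of slope at most 1. Put $W=O^{-1}F^mO$. Item 1 is clear.

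The successive coordinates along an orbit of $F$ satisfy
$$w_{i+1}=w_{i-1}+a(w_i).$$
If $w_iw_{i+1}\ge0$, the moduli of the terms of each parity are nondecreasing from this pair forward. If $w_iw_{i+1}\le0$, they are nondecreasing from this pair backward. Thus an orbit segment with both ends in $[-3,3]^2$ has all its terms in $[-3,3]$.

The same holds for the linear recurrence, and the two recurrences agree on $[-3,3]$. Since $O\Omega\subset[-3,3]^2$, item 2 follows. $\dashv$

For $|j|\le\ell'$ define adjacent thin rectangles $\iota_j(Q)\subset Q_n$ by
$$\iota_j(u,y)=\Big(\frac12+\frac{sq}{q'}(j+u),\ \frac12+\frac{y-1/2}{s}\Big).$$

**Proposition 7.** *There is a program of length at most $\ell/2$, using boundedly many different letters, with the following property. Let each $\gamma_j$, $|j|\le\ell'$, be an $(n+1)$-letter or the identity, with at most $q_{n-1}$ different letters occurring. Then the program computes the map $\Lambda$ that equals $\iota_j\gamma_j\iota_j^{-1}$ on each $\iota_j(Q)$ and is the identity elsewhere.*

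$\vdash$ Use the coordinates $(\bar u,\bar y)=s(u-\frac12,y-\frac12)$ and put $\sigma=s^2q/q'$. Then
$$\iota_j(u,y)=(\sigma(j+u),\,y-\tfrac12).$$
All the rectangles lie in the strip $|\bar u|\le\sigma(\ell'+1)$. Choose $m$ with
$$\theta^{-1}<\theta^m\sigma(\ell'+1)\le1 .$$
Since $\ell'=q^{12}$ and $A$ is large, $1\le m\le\log q'$.

Take $W$ from Lemma 6 and apply Lemma 4 to its shears with $\rho=C\log q'$. As $\log q'$ is much smaller than $s$, we obtain a word in $n$-letters that agrees with $W$ on $\Omega$. Call this word $W$ again. The program is the list $(\mathrm{id},W,\mathrm{id},W,\mathrm{id})$ repeated $q_{n-1}$ times. It has the required length.

Different rectangles have disjoint interiors, so we can treat one letter $\gamma=[\mathsf V,\mathsf H]^{\pm1}$ at a time. Let $\Psi,\Phi$ be the Hamiltonians of $\mathsf V,\mathsf H$. Let $\hat{\mathsf V},\hat{\mathsf H}$ be the plane shears with Hamiltonians
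$$\hat\Psi(\bar u)=\sigma\sum_{j:\,\gamma_j=\gamma}\Psi(\bar u/\sigma-j),\qquad \hat\Phi(\bar y)=\sigma\Phi(\bar y+\tfrac12).$$
By the support condition in Definition 3, $[\hat{\mathsf V},\hat{\mathsf H}]^{\pm1}$ is the part of $\Lambda$ belonging to $\gamma$.

With $\chi$ as in Lemma 4, let $b$ and $g$ be the time-one maps of
$$\chi(2\bar u)\hat\Phi(\bar y)\qquad\text{and}\qquad\hat\Psi(\theta^{-m}\bar u)\chi(\bar y).$$
Both Hamiltonians carry the factor $\sigma$, and $\theta^m\sigma\ge1/(\theta(\ell'+1))$. Hence both are $n$-small. Put $a=W^{-1}gW$.

**Claim.** $a=\hat{\mathsf V}$ on $[-1,1]^2$.

Let $z=(\bar u,\bar y)\in[-1,1]^2$. First suppose $|\theta^m\bar u|\le1$. The shear $\hat{\mathsf V}$ moves points by less than 1, so $z$, $\hat{\mathsf V}z$ and their images under $D^m$ all lie in $\Omega$. The cutoff $\chi(\bar y)$ equals 1 along the segment joining these two images. Lemma 6 gives
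$$gWz=gD^mz=D^m\hat{\mathsf V}z=W\hat{\mathsf V}z .$$
Now suppose $|\theta^m\bar u|>1$, so that $\hat{\mathsf V}z=z$. The support of $g$ lies in $[-1,1]\times[-2,2]\subset\Omega$. If it contained $Wz$, then $Wz=D^mz$ by Lemma 6, which is impossible. So $az=z$. This proves the claim.

The support of $b$ lies in $[-1,1]^2$, so $aba^{-1}=\hat{\mathsf V}b\hat{\mathsf V}^{-1}$. Also $b=\hat{\mathsf H}$ on the support of $\hat{\mathsf V}$. Therefore
$$[a,b]=\hat{\mathsf V}\,(b\hat{\mathsf V}^{-1}b^{-1})=[\hat{\mathsf V},\hat{\mathsf H}].$$
One copy of $(\mathrm{id},W,\mathrm{id},W,\mathrm{id})$ computes both $[a,b]$ and its inverse. $\dashv$

The identity in Proposition 7 holds at every point. We know nothing about $a$ far from the origin, but the commutator removes that part of it.

## 4 A representation of $T$ by rectangles

We need tall towers that add little entropy.

**Lemma 8.** *For every $R$ there is a set $Z\subset X$ of positive measure, with all return times at least $R$, that has the following property. For every $N$, the times of the visits of $\omega,\dots,T^{N-1}\omega$ to $Z$ are determined by the $\mathcal P_1$-name of $\omega$ of length $2N$ together with a quantity taking at most $(N+1)^3$ values.*

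$\vdash$ If all the $\mathcal P_k$-processes are periodic, their periods tend to infinity. Take for $Z$ an atom of a process with large period. The first visit determines the others.

Otherwise the $\mathcal P_1$-process is aperiodic. Let $m\ge3R$. Some word of length $m$ and positive measure has no period $\le m/3$. Indeed, by the Fine–Wilf theorem [FiW], a word of length at least $p+p'$ with periods $p,p'$ has period $\gcd(p,p')$. If all windows of length $m$ in a typical name had periods $\le m/3$, consecutive windows would have the same least period, and the name would be periodic.

Let $Z$ be the cylinder of such a word. Its return times exceed $m/3$. For $N\ge m$ the name determines the visits, and for $N<m$ there are at most three visits. $\dashv$

An *$n$-pixel* is a dyadic square in $Q$ of side $2^{-q_{n-1}}$. We will define a clock $\tau_n:X\to\{0,\dots,q_n-1\}$ and an $n$-pixel $z_n(\omega)$.

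Given these at levels $n$ and $n+1$, put $\omega^*=T^{-\tau_{n+1}(\omega)}\omega$. Let $w_n(\omega)$ be the itinerary of $(\tau_n,z_n,\mathcal P_{k_n})$ along $\omega^*,\dots,T^{q_{n+1}-1}\omega^*$. The *phase* of such an itinerary is its first $\tau_n$-entry. An itinerary is *heavy* if its probability is at least $2^{-q_{n-1}^{3/2}}$.

Partition $[0,1]$ into intervals $I_i$ whose lengths are the probabilities of the phases $i$. Cut each band $[0,1]\times I_i$ vertically into rectangles $\Delta_w$, one for each itinerary $w$ of phase $i$, with area equal to the probability of $w$.

**Proposition 9.** *The functions $\tau_n,z_n$ can be chosen so that for every $n\ge1$:*

1. *The law of $(\tau_n,z_n)$ is within $C\eta_n$ of the uniform law in total variation.*
2. *We have $z_n(\omega)=z_n(T^{-\tau_n(\omega)}\omega)$. Outside a set of measure $\eta_n$, we have $\tau_n(T^i\omega)\equiv\tau_n(\omega)+i\pmod{q_n}$ for all $|i|\le q_{n+1}$.*
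3. *Outside a set of measure $\eta_n$, the itinerary $w_n(\omega)$ is heavy and $z_{n+1}(\omega)\subset\Delta_{w_n(\omega)}$.*

$\vdash$ At level $n$ we choose a large multiple $S_n$ of $q_n$. We then choose a set $Z_n$ from Lemma 8 with much larger return times. Let $\nu_n(\omega)$ be the least $j\ge0$ with $T^{-j}\omega\in Z_n$, and put
$$\tau_n=\nu_n\bmod q_n,\qquad J_n=\lfloor\nu_n/S_n\rfloor\bmod2^{3q_{n-1}} .$$
The second assertion of item 2 holds once $\mu(Z_n)$ is small. Suppose that the first $n$ levels have been defined.

**Independence.** We claim that $(\tau_{n+1},w_n,J_{n+1})$ can be made as close as we like to being independent, with the first and third entries uniform.

Drop the index $n+1$ from $\tau,J,S,Z$. The set $\{\tau=t,\ w_n=w,\ J=a\}$ differs from the $T^t$-image of $\{\tau=0,\ w_n=w,\ J=a\}$ by measure at most $Cq'\mu(Z)$. So it suffices to treat $t=0$.

Let $F$ be the indicator that the itinerary starting at $\omega$ is $w$, and let $E_a=\{\tau=0,\ J=a\}$. Then
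$$\mu(T^{q'}E_a\,\triangle\,E_a)\le Cq'(S^{-1}+\mu(Z)),\qquad\mu(T^SE_a\,\triangle\,E_{a+1})\le CS\mu(Z).$$
Choose $K$ so that $K^{-1}\sum_{i<K}F\circ T^{q'i}$ is close in $L^1$ to its $T^{q'}$-invariant limit $F^\infty$, for each of the finitely many $w$. Next choose $S$ large, and then $\mu(Z)$ small.

The first estimate shows that $\int_{E_a}F$ is close to $\int_{E_a}F^\infty$. Since $F^\infty$ is $T^S$-invariant, the second shows that this integral is nearly independent of $a$. The claim follows.

**The pixels.** If $w=w_n(\omega)$ is heavy, list the $(n+1)$-pixels contained in $\Delta_w$. Let $z_{n+1}(\omega)$ be the one whose number is $J_{n+1}(\omega)$ modulo the length of the list. Otherwise let it be a fixed pixel. Both $w_n$ and $J_{n+1}$ take the same values at $\omega$ and $\omega^*$, which gives the first assertion of item 2. At level 1 we use the same rule with a constant itinerary and $\Delta_w=Q$.

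Both sides of a heavy rectangle are at least $2^{-q_{n-1}^{3/2}}$, which is far larger than a pixel of level $n+1$. So the listed pixels fill all but a fraction $\eta_n$ of it. Items 1 and 3 will follow once we know that the heavy itineraries have total probability at least $1-\eta_n$.

**The entropy.** By induction, $(\tau_n,z_n)(\omega)$ is determined by the itineraries of $\mathcal P_{k_n}$ and of $(\tau_m,J_m)_{m\le n}$ over the times $[-2q_n,2q_n]$. Hence $w_n(\omega)$ is determined by $\tau_{n+1}(\omega)$ and these itineraries over a fixed interval of length $N=5q_{n+1}$.

On that interval, the itinerary of $(\tau_m,J_m)$ is determined by its initial value, the visits to $Z_m$, and the first time at which $S_m$ divides $\nu_m$. Lemma 8 and (2) give
$$H(w_n)\le\log q_{n+1}+H_{2N}(\mathcal P_{k_n})+\sum_{m\le n}\big(\log q_m+3q_{m-1}+4\log(N+1)\big)\le7q_{n-1}.$$
By Markov's inequality, the itineraries that are not heavy have total probability at most $7q_{n-1}^{-1/2}\le\eta_n$. $\dashv$

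Define the rectangle
$$Y_n(\omega)=c_{n,\tau_n(\omega)}(z_n(\omega))\subset\mathbb A .$$
For $v\in Q$, let $\psi_n(\omega,v)$ be the point with relative position $v$ in $Y_n(\omega)$. From now on probabilities refer to $\mu\times\lambda$ on $X\times Q$. By item 1, the law of $\psi_n$ is within $C\eta_n$ of area.

## 5 The method of conjugacy

### 5.1 Gauges and skeletons

A *gauge* of level $n$ is a diffeomorphism $G$ of $\mathbb A$ with $Gc_t=c_tG_t$ for all $t$, where each $G_t$ is supported in $Q_n$. For a gauge,
$$GR_nG^{-1}=R_n\,\partial G,\qquad\text{where }(\partial G)_t=G_{t+1}G_t^{-1}.$$

Concatenate the programs of Propositions 7 and 5, in that order, and write the result as a sequence of *slots*. Each word $W$ contributes its letters in order of application, then one empty slot, then the letters of $W^{-1}$. Pad the sequence with empty slots to length $\ell$.

Let $\gamma_1,\dots,\gamma_\ell$ be the contents of the slots, an empty slot standing for the identity. Put $\gamma_0=\mathrm{id}$ and $\gamma_{-j}=\gamma_j^{-1}$. At most $C\eta^{-2}$ different letters occur.

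The *service times* are $t=jq_{n-1}\in\mathbb Z/q$ for $|j|\le\ell$. The *skeleton* $G_n$ is the gauge that is trivial on column 0 and satisfies $(\partial G_n)_t=\gamma_j$ at these times, with $(\partial G_n)_t=\mathrm{id}$ at all other times. It exists because $\gamma_\ell\cdots\gamma_1=\mathrm{id}$.

The skeleton is trivial at the *reading times* $\ell q_{n-1}<t<q-\ell q_{n-1}$. These make up all but a fraction $\eta$ of the times. The skeletons depend only on the parameters of Section 2.

### 5.2 The inductive hypotheses

We construct diffeomorphisms $K_n,P_n$ of $\mathbb A$, equal to the identity near the boundary, and closed sets $U_n$. With $\rho_n=q_n^{-2}$, we require:

- **(I1)** $U_n$ contains $\partial\mathbb A$ and $c_0(Q_n^+)$, misses the interior of $c_t(Q_n^+)$ for $t\ne0$, and meets every orbit of $R_n$.
- **(I2)** $K_n=P_n$ on the $4\rho_n$-neighborhood of $U_n$, and on $c_t(Q_n)$ for every service time $t$.
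- **(I3)** $P_n$ is $q_{n-1}$-bounded, and $K_n^{\pm1}$ have Lipschitz constants at most $2^{q_{n-1}/4}$.

Note that the $4\rho_n$-neighborhood of $U_n$ misses $c_t(Q_n)$ for $t\neq0$. The periodic approximations are
$$f_n=K_nG_nR_nG_n^{-1}K_n^{-1}=K_n\,R_n\,\partial G_n\,K_n^{-1}.$$
To start, take $K_1=P_1=\mathrm{id}$. Let $U_1$ be the complement of the interiors of the sets $c_t(Q_1^+)$, $t\ne0$.

For the rest of this section assume (I1)–(I3) at level $n$. Write $R=R_n$ and $R'=R_{n+1}$.

### 5.3 Squeezing and twisting

We first define a $q$-bounded map $h$ commuting with $R$. It brings the service columns of level $n+1$ to the center of column 0, and it gives the other points the phases prescribed by Section 4.

Use the coordinate $u=qx$, taken modulo 1 in $[-\frac12,\frac12]$. Let $e$ be the time-$(\ln s)$ map, in the coordinates $(u,y)$, of the Hamiltonian
$$u\,(y-\tfrac12)\,\chi_1(u)\chi_2(y).$$
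Here $\chi_1$ equals 1 for $|u|\le\eta/2$ and vanishes for $|u|\ge\eta$. The function $\chi_2$ equals 1 on $[\eta'/2,1-\eta'/2]$ and vanishes near 0 and 1.

Both $n$ and $\ln s$ are $O(\log\log q)$. By Gronwall's inequality, the $C^r$ norm of $e$ in these coordinates is at most $\exp((\log\log q)^{c_r})$. So $e$ is $q$-bounded.

Let $I_i$ be the intervals of Section 4. Choose a $q$-bounded function $\vartheta(y)$ such that:

- $\vartheta=0$ near 0 and 1;
- $\vartheta=1/(2q)$ for $|y-\frac12|\le1/s$;
- $\vartheta\equiv i\alpha_n\pmod1$ on $I_i$ for every $i$, outside a set of total length $C\eta$.

This is possible by discarding the intervals shorter than $4\eta/q$ and making transitions on the scale $\eta/q$. Let $h$ be $e$ followed by $(x,y)\mapsto(x+\vartheta(y),y)$.

By (1), $c'_{jq}(u,y)=((j+u)/q',y)$. For $|j|\le\ell'$ and $(u,y)\in Q_{n+1}^+$, the flow defining $e$ is linear along the trajectory of this point. Consequently
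$$h\,c'_{jq}=c_0\,\iota_j\quad\text{on }Q^+_{n+1},\qquad|j|\le\ell'.\tag{3}$$

### 5.4 Changing the rotation number

The difference between $R$ and $hR'h^{-1}$ is too large to be conjugated by $K_n$. We move it to the set where $K_n=P_n$.

**Lemma 10.** *There are $n$-small maps $\kappa$ and $\xi$ with*
$$\kappa hR'h^{-1}\kappa^{-1}=\xi R .$$
*The map $\kappa$ is the identity on the $\rho$-neighborhood of $U_n$. The Hamiltonian of $\xi$ is supported in the $4\rho$-neighborhood of $U_n$.*

$\vdash$ Let $\varepsilon=1/(qq')$ and $g_a=hR_{\alpha_n+a\varepsilon}h^{-1}$ for $0\le a\le1$. This path starts at $R$ and is generated by the Hamiltonian $\varepsilon\hat y$, where $\hat y=y\circ h^{-1}$. All powers of $g_a$ are $q$-bounded, with the same exponents. For $0\le t\le q$, the maps $g_a^{-t}$ and $R^{-t}$ are within $\rho$ of each other.

Mollifying an indicator function gives a $q$-bounded function $\chi:\mathbb A\to[0,1]$ that equals 1 on the $2\rho$-neighborhood of $U_n$ and vanishes outside the $3\rho$-neighborhood. Put
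$$v_a=-\varepsilon\sum_{t\ge0}(\hat y\circ g_a^{-t})\prod_{i=0}^t(1-\chi\circ g_a^{-i}).$$
By (I1) all terms with $t\ge q$ vanish. Leibniz's rule, with each factor $1-\chi\circ g_a^{-i}$ lying in $[0,1]$, shows that $v_a$ is $n$-small.

The definition gives $v_a=(1-\chi)(v_a\circ g_a^{-1}-\varepsilon\hat y)$. Hence $v_a$ vanishes where $\chi=1$, and
$$\varepsilon\hat y+v_a-v_a\circ g_a^{-1}=\chi\cdot(\varepsilon\hat y-v_a\circ g_a^{-1}).\tag{4}$$

Let $\kappa_a^{-1}$ be the flow of the time dependent Hamiltonian $-v_a$. By the chain rule, the path $\kappa_ag_a\kappa_a^{-1}$ is generated by the left side of (4) composed with $\kappa_a^{-1}$. This Hamiltonian is $n$-small. By (4) it is supported in the $4\rho$-neighborhood of $U_n$. Take $\xi$ to be its time-one map and $\kappa=\kappa_1$. $\dashv$

In particular $\kappa$ fixes $c_0(Q_n^+)$ pointwise, and $\xi$ fixes $c_t(Q_n)$ pointwise for $t\ne0$.

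### 5.5 Matching the two levels

**Lemma 11.** *Write $\kappa h\psi_{n+1}(\omega,v)=c_t(z)$ with $0\le t<q$. There is a permutation $\pi$ as in Proposition 5 such that, outside an event of probability $C\eta$,*
$$t=\tau_n(\omega)\qquad\text{and}\qquad\tilde\pi(z)\in z_n(\omega).$$

$\vdash$ We discard boundedly many events of probability $C\eta$. Since $\kappa h$ preserves area, the law of $(t,z)$ is within $C\eta$ of uniform. Write $\tau=\tau_{n+1}(\omega)$, $w=w_n(\omega)$ and $\psi_{n+1}=c'_\tau(u',y')$. Let $i$ be the phase of $w$.

**The column.** By (1),
$$\psi_{n+1}=(\tau\alpha_n+u/q,\ y'),\qquad u=(\tau+qu')/q'.$$
We may assume that $2\eta\le u\le1-2\eta$, so that $e$ fixes this point. By Proposition 9 we may also assume that $y'\in I_i$, that $\vartheta(y')\equiv i\alpha_n$, and that $\tau_n(\omega)\equiv i+\tau\pmod q$. Then $h\psi_{n+1}=c_{i+\tau}(u,y')$. The map $\kappa$ moves points by less than $\eta/q$, so $t=\tau_n(\omega)$.

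**The pixel is a function of $z$.** The rectangles $c'_j(\Delta_{w^*})$, with $0\le j<q'$ and $w^*$ an itinerary, tile $\mathbb A$. Define $F(z)$ to be the $z_n$-entry in place $j$ of $w^*$ when
$$(\kappa h)^{-1}c_0(z)\in c'_j(\Delta_{w^*}).$$

We may assume $z\in Q_n$. Since $\xi$ fixes $c_1(z),\dots,c_t(z)$, we have $(\xi R)^{-t}c_t(z)=c_0(z)$. Also $\tau\ge q>t$, because $u\ge2\eta$. Lemma 10 now gives
$$(\kappa h)^{-1}c_0(z)=R'^{-t}\psi_{n+1}=c'_{\tau-t}(u',y')\in c'_{\tau-t}(\Delta_w).$$
Therefore $F(z)=z_n(T^{\tau-t}\omega^*)=z_n(T^{-t}\omega)=z_n(\omega)$.

**The permutation.** We may assume that $w$ is heavy. There are at most $q'2^{q_{n-1}^{3/2}}$ rectangles $c'_j(\Delta_{w^*})$ with $w^*$ heavy. The map $(\kappa h)^{-1}c_0$ has Lipschitz constant at most $q^c$ and divides area by $q$. So the fine squares whose images meet the boundary of one of these rectangles have total area at most
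$$q^c\,q'\,2^{q_{n-1}^{3/2}-L}\le\eta .$$
Let $F_1(\Delta)$ be the value of $F$ at the center of the fine square $\Delta$. We have shown that, outside an event of probability $C\eta$, $F_1$ takes the value $z_n(\omega)$ on the fine square containing $z$.

Both $z$ and $z_n(\omega)$ are nearly uniform. Thus the law of $F_1$ under area is within $C\eta$ of the uniform law on pixels. For each pixel $p$, match as many as possible of the fine squares in the tiles having $F_1=p$ with fine squares in the tiles contained in $p$. Complete this matching to a permutation $\pi$.

Then $\pi(\Delta)\subset F_1(\Delta)$ for fine squares of total area at least $1-C\eta$. Proposition 5 finishes the proof. $\dashv$

### 5.6 The inductive step

**Proposition 12.** *There are $K_{n+1},P_{n+1},U_{n+1}$ satisfying (I1)–(I3) such that:*

1. *$f_{n+1}=a_nf_nb_n$, where $a_n$ and $b_n$ are $n$-small;*
2. *$K_{n+1}\psi_{n+1}(\omega,v)\in K_n(Y_n(\omega))$ outside an event of probability $C\eta_n$.*

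$\vdash$ Let $\Lambda$ be the map of Proposition 7 for the letters of the skeleton $G_{n+1}$. Let $\hat\Lambda$ be the gauge of level $n$ equal to $\Lambda$ on column 0 and trivial on the other columns. By (3) and Lemma 10,
$$\kappa h\,(R'\,\partial G_{n+1})\,(\kappa h)^{-1}=\xi R\hat\Lambda.\tag{5}$$

Fill the empty slots among $1,\dots,\ell$ with the $n$-small maps for which the two programs compute $\Lambda$ and $\tilde\pi$. The product along these slots is then $\tilde\pi\Lambda$. For each map placed in a slot $j$ of the second program, place its inverse in slot $-j$. The product along the slots $-\ell,\dots,-1$ is then $\tilde\pi^{-1}$.

Let $g$ be the gauge consisting of the inserted maps, each at its service time. Define a gauge $\Gamma$ by
$$\Gamma_0=\mathrm{id},\qquad\Gamma_{t+1}=(\partial G_n)_t\,g_t\,\Gamma_t\,\hat\Lambda_t^{-1}.$$
Then $\Gamma_1=\Lambda^{-1}$, and $\Gamma_t=\tilde\pi$ at the reading times. Also $\Gamma_q=\mathrm{id}$, so $\Gamma$ is well defined. By construction,
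$$\Gamma R\hat\Lambda\Gamma^{-1}=R\,\partial G_n\,g.\tag{6}$$
The maps $\Gamma$ and $\xi$ have disjoint supports, so they commute. Put
$$K_{n+1}=K_n\Gamma\kappa h,\qquad P_{n+1}=P_n\kappa h .$$

**Items 1 and 2.** From (5) and (6),
$$f_{n+1}=K_n\,\xi R\,\partial G_n\,g\,K_n^{-1}=(K_n\xi K_n^{-1})\,f_n\,(K_ngK_n^{-1}).$$
By (I2), $K_n$ may be replaced by $P_n$ in both outer factors. They are therefore $n$-small. Item 2 follows from Lemma 11, since $t$ is a reading time outside an event of probability $C\eta$.

**Hypothesis (I1).** Let $U_{n+1}$ be the preimage under $\kappa h$ of the closed $\rho$-neighborhood of $U_n$, with the interiors of the sets $c'_t(Q_{n+1}^+)$, $t\ne0$, removed. It contains the boundary, and by (3) it contains $c'_0(Q^+_{n+1})$.

Consider an orbit $\{c'_t(z)\}$ of $R'$. If $z\in Q^+_{n+1}$, it meets $U_{n+1}$ at $t=0$. Otherwise it avoids the removed sets. Its image under $\kappa h$ is an orbit of $\xi R$, which stays within $\rho$ of an $R$-orbit for $q$ steps. So again it meets $U_{n+1}$.

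**Hypothesis (I2).** The map $\kappa h$ has Lipschitz constant at most $q^c$. Hence it sends the $4\rho'$-neighborhood of $U_{n+1}$ into the $2\rho$-neighborhood of $U_n$. By (3) it sends the sets $c'_{jq}(Q_{n+1})$, $|j|\le\ell'$, into $U_n$. On these images $\Gamma=\mathrm{id}$ and $K_n=P_n$.

**Hypothesis (I3).** The bounds on $\kappa h$ were obtained without using any derivative bound from earlier stages. The chain rule gives
$$\|P_{n+1}\|_{C^r}\le q_n^{c_r}\|P_n\|_{C^r}.$$
Hence $\|P_{n+1}\|_{C^r}\le(q_1\cdots q_n)^{c_r}\le q_n^{2c_r}$, with exponents independent of $n$.

Each $\Gamma_t$ is a product of at most $3\ell$ letters and $n$-small maps. So $\Gamma^{\pm1}$ have Lipschitz constants at most $q^{C\ell}\le2^{q_{n-1}^{14}}$. For large $A$ this gives the required bound for $K_{n+1}^{\pm1}$. $\dashv$

## 6 Passing to the limit

### 6.1 Proof of Theorem 1

$\vdash$ **Smooth convergence.** For fixed $r$, the Hamiltonians of $a_n$ and $b_n$ have $C^r$ norms at most $q_n^{c_r-A_n}$. These are summable, because $A_n\to\infty$. Concatenating the isotopies shows that $a_n\cdots a_1$ and $b_1\cdots b_n$ converge in $C^\infty$ to diffeomorphisms. Thus $f_n$ converges in $C^\infty$ to an area preserving diffeomorphism $f$ of $\mathbb A$.

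Near the boundary, $f_n=R_{\alpha_n}$. So $f$ agrees to infinite order along the boundary with $R_\alpha$, where $\alpha=\lim\alpha_n$. By (1), $\alpha$ is irrational.

A smooth function that is flat along $y=0$ is smooth in the coordinate $\sqrt y\,e^{2\pi ix}$, with continuous dependence in the $C^\infty$ topology. Hence $f$, and the convergence $f_n\to f$, descend to the disc and the sphere when boundary circles are collapsed. They also descend to the torus when the two circles are identified. It therefore suffices to work on $\mathbb A$.

**The factor map.** Put $\varphi_n=K_n\psi_n$. By (I3), the set $K_n(Y_n(\omega))$ has diameter at most $d_n=2^{-q_{n-1}/2}$. It contains $\varphi_n$, and by Proposition 12 it contains $\varphi_{n+1}$ outside an event of probability $C\eta_n$.

Since $\sum\eta_n<\infty$, the maps $\varphi_n$ converge almost surely. The limit $\varphi$ does not depend on $v$, because $d_n\to0$. Its law is $\lambda$.

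Outside an event of probability $C\eta_n$, we have $\tau_n(T\omega)=\tau_n(\omega)+1$, and both are reading times. Then $z_n(T\omega)=z_n(\omega)$, so
$$\varphi_n(T\omega,v)=K_nR_n\psi_n(\omega,v)=f_n\varphi_n(\omega,v).$$
In the limit, $\varphi T=f\varphi$.

**Generation.** Outside an event of probability $C\sum_{m\ge n}\eta_m$, the point $\varphi(\omega)$ is within $2d_{n+1}$ of $K_n(Y_n(\omega))$. By (I3), the point $K_n^{-1}\varphi(\omega)$ is then within $2^{-q_n/4}$ of $Y_n(\omega)$.

This last point is uniformly distributed. The probability that it lies within $2^{-q_n/4}$ of the boundary of some rectangle $c_{n,t}(p)$, with $p$ an $n$-pixel, is at most
$$Cq_n2^{q_{n-1}-q_n/4}\longrightarrow0 .$$
So $Y_n$ is determined by $\varphi$, with an error probability tending to zero.

By Proposition 9, $Y_{n+1}$ determines $w_n$ outside a set of measure $\eta_n$. Together, $w_n$ and $\tau_{n+1}$ determine the atom of $\mathcal P_{k_n}$ containing $\omega$. Since $k_n\to\infty$, every $\mathcal P_k$ is measurable with respect to $\varphi$. The translates of these partitions generate, so $\varphi$ is an isomorphism.

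**Periodic points.** We use the following consequence of [Fr, Theorem 2.1]. Let $g$ be an orientation preserving homeomorphism of the open annulus, homotopic to the identity, with every point nonwandering. Call an open disc $D$ in the universal cover *returning* for a lift $\tilde g$ if $\tilde gD\cap D=\emptyset$ and some positive iterate of $D$ meets $D+(m,0)$ with $m\neq0$. If there are returning discs with both signs of $m$, then $g$ has a fixed point.

Take the lifts of $f_n$ and $f$ that translate the boundary by $\alpha_n$ and $\alpha$. Suppose $f$ has a periodic point. It is interior and has a rational rotation number $\alpha^*\ne\alpha$. Choose a rational $a/b$, with $b>0$, strictly between them.

A small disc around a lift of this point is returning for $\tilde f^{\,b}-(a,0)$, with the sign of $\alpha^*-a/b$. It remains so for $\tilde f_n^{\,b}-(a,0)$ when $n$ is large. This last map is conjugate to the translation by $b\alpha_n-a$, so it also has returning discs of the opposite sign. But every point is periodic for $f_n^b$, and none is fixed once $q_n>b$. This is a contradiction. $\dashv$

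### 6.2 Proof of Corollary 2

$\vdash$ A system with discrete spectrum is a rotation of a compact metrizable abelian group. Let $\mathcal P_k$ record the dyadic arcs of length $2^{-k}$ containing the values of the first $k$ characters. There are at most $(2^kN)^k$ names of length $N$.

For an interval exchange, the dyadic partitions have $O(N)$ names of length $N$. For a subshift, use the partition by the central symbol. In each case $H_N$ is at most the logarithm of the number of names.

For item 3, choose increasing finite partitions with diameters tending to zero, such that the $\varepsilon$-neighborhood of the boundary of each has measure $O(\varepsilon)$. Partitions generated by balls with suitable radii have this property, because a monotone function is differentiable almost everywhere.

Fix one such partition $\mathcal P$, and put $\Lambda_N=\max_{0\le i\le N}\|Dg^i\|$. Outside a set of measure $O(1/N)$, the first $N$ iterates of a point stay more than $N^{-2}$ from the boundary of $\mathcal P$. The name of such a point is determined by its position to within $N^{-2}/\Lambda_N$. The exceptional set contributes $O(1)$ to the entropy. Thus
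$$H_N(\mathcal P)=O(\log N+\log\Lambda_N)=N^{o(1)}.\qquad\dashv$$

### 6.3 Two further problems

The first problem is to decide whether entropy growth $O(N^\gamma)$, for some fixed $\gamma>0$, suffices for a $C^\infty$ model on the disc. Our proof needs $A_n\to\infty$ for smoothness, and it uses (2) to read a whole name of length $q_{n+1}$ with a program of level $n$. These two requirements are what limit it to subpolynomial growth.

The second is to extend Theorem 1 to surfaces of higher genus, where there is no circle action to start from.
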